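\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,latexsym,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{notation}{Notation}

\newcommand{\proof}{{\it Proof: }}
\newcommand{\qed}{\hspace*{\fill} $\Box$ \vspace{3mm}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}

\begin{document}

\title{Connectedness of the product replacement graphs of the alternating and symmetric groups for a small number of generators}
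\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any two generating $k$-tuples of the alternating or symmetric group of degree $n$ are Nielsen equivalent as soon as $k\geq C(\log n)^{1/4}\log\log n$, where $C$ is an absolute constant.

Conjectures of Wiegold and of Diaconis and Graham predict that $k\geq 3$ is enough. These remain open; the published bounds known to us grow linearly with $n$.
\end{abstract}

KEY WORDS: Nielsen equivalence, Wiegold's conjecture, product replacement graph, property (T), entropy.

MATHEMATICS SUBJECT CLASSIFICATION: 20F05, 20B30, 20F28, 20P05.

\section*{Introduction}

Nielsen's transformations were introduced in order to pass from one basis of a free group to another. They make sense for a $k$-tuple of elements of any group $G$: one multiplies an entry by another one, or inverts an entry. Two tuples joined by a sequence of such moves are called Nielsen equivalent. Generating $k$-tuples are the same as epimorphisms from the free group $F_k$ onto $G$, and their equivalence classes are the orbits of $\Aut(F_k)$.

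For $G=\mathbb Z$ the Euclidean algorithm brings every generating tuple to the form $(1,0,\dots,0)$. For a finite group one hopes for a similar normal form whenever $k$ exceeds the least number of generators. The question occurs in topology, where the classes correspond to the free actions of $G$ on a handlebody (\cite{MW}). It occurs also in computational group theory, where it asks whether the graph on which the product replacement algorithm walks is connected (see the surveys \cite{Pak}, \cite{Lu}).

The model result is the theorem of Dunwoody (\cite{Du}), which gives a positive answer for solvable groups. For a finite simple group $G$ and $k\geq3$, Wiegold's conjecture asserts that there is only one class, up to automorphisms of $G$. Gilman and Evans proved that all the redundant tuples, those containing a shorter generating tuple, are equivalent, and settled some families of Lie rank one (\cite{Gi}, \cite{Ev}). Avni and Garion treated groups of Lie type when $k$ is large in terms of the rank (\cite{AG}). Recent progress on the weaker question whether the kernel of $F_k\to G$ can be characteristic concerns again groups of a fixed Lie type (\cite{Rep}).

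Much less is known for the alternating and symmetric groups, where connectedness was conjectured, for $S_n$, by Diaconis and Graham (\cite{DG}). Cooperman and Pak verified by computer the case of triples in $A_n$ for $n\leq 11$ (\cite{CP}). For general $n$, the published bounds known to us are linear in $n$: for instance $k\geq n+1$ suffices, by Whiston's theorem on irredundant generating sets (\cite{Wh}).

We show here that it suffices to have
$$k\geq C(\log n)^{1/4}\log\log n .$$
We do not reach a bound independent of $n$, so that the conjectures themselves are not settled.

The whole problem is to modify a tuple so that a part of it already acts transitively on a given $G$-set. It is easy to divide the number of orbits by a constant with each new entry, but this costs a logarithmic number of entries. We prove instead that, if the orbits grow too slowly, then there are two partitions of comparable entropy such that most translates of the first are almost coarser than the second. An expansion property forces the first one to have a very large block. A last argument absorbs the remaining points at a doubly exponential rate.

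We use two deep results: the estimate of Kaluba, Kielak and Nowak for the Kazhdan constants of $\SAut(F_k)$ (\cite{KKN}), and the classification of the $6$-transitive groups. The relevance of property (T) to product replacement was discovered by Lubotzky and Pak (\cite{LP}), who applied it to the mixing inside one class. Several tools are also borrowed: random subproducts (\cite{BLS}), angles between spaces of invariant vectors (as in \cite{EJ}), the application of a spectral gap to the conjugates of a projection (\cite{LZ}), and the notion of common information (\cite{GK}).

\section{Preliminaries}

Logarithms are in base $2$. The group $G$ is finite, and Hilbert spaces are finite dimensional.

\paragraph{Moves relative to a subgroup.}
Let $H\leq G$. The {\em $H$-moves} on a tuple $(y_1,\dots,y_\nu)\in G^\nu$ change one entry, in one of the following ways:
\begin{itemize}
\item $y_a\mapsto y_ay_b^{\pm1}$ or $y_a\mapsto y_b^{\pm1}y_a$, with $a\neq b$ (transvections);
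\item $y_a\mapsto y_a^{-1}$ (inversions);
\item $y_a\mapsto hy_a$, with $h\in H$.
\end{itemize}
The first two kinds are the Nielsen moves. They generate the action of $\Aut(F_\nu)$, which includes the permutations of the entries. The transvections generate the action of its subgroup $\SAut(F_\nu)$ of index two.

\begin{definition}
An {\bf $H$-class of length $\nu$} is an orbit $X\subset G^\nu$ of the group generated by the $H$-moves. It is {\bf generating} if $\langle H,y_1,\dots,y_\nu\rangle=G$ for one, hence for all, of its tuples.
\end{definition}

We give $X$ the uniform probability, and regard the entries as random variables.

\begin{remark}\label{words}\normalfont
Let $w$ be a word in the letters $y_a^{\pm1}$ and in elements of $H$. If $y_p$ occurs exactly once in $w$, then replacing $y_p$ by $w$ is a bijection of $X$. Hence $w$ has the same law as $y_1$. Suppose moreover that $y_q$ occurs exactly once in a second word $w'$, that $y_p$ does not occur in $w'$, and that $y_q$ does not occur in $w$. Making the two replacements, we see that $(w,w')$ has the same law as $(y_1,y_2)$.
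\end{remark}

\paragraph{Stages.}
Set $H_i:=\langle H,y_1,\dots,y_i\rangle$. The {\em stage $i$} of a tuple is the datum of $y_1,\dots,y_i$ and of the $H_i$-class of $(y_{i+1},\dots,y_\nu)$. It determines the earlier stages. Conditionally on the stage $i$, the tail $(y_{i+1},\dots,y_\nu)$ is uniform in an $H_i$-class, which is generating if $X$ is.

We shall also make auxiliary random choices. A random object is said to be {\em chosen at stage $i$} if its conditional law, given the tuple, depends only on the stage $i$. The symbols $\E$ and $\Prob$ refer to the tuple and to all these choices.

\paragraph{Property (T).}
The following is the bound on Kazhdan constants proved in \cite{KKN}.

\begin{thm}\label{T}
There is an absolute constant $C_0$ such that, for $\nu\geq7$, for every unitary representation of $\SAut(F_\nu)$ and every vector $v$, the distance from $v$ to the space of invariant vectors is at most $C_0\sqrt{\nu}\,\max_s\|sv-v\|$, where $s$ runs over the transvections.
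\end{thm}

\paragraph{Partitions and entropy.}
Let $\sP,\sQ$ be partitions of a finite $G$-set $\Om$, and let $\sP(\om)$ denote the block containing $\om$. We set
$$\Ent(\sP):=\frac1{|\Om|}\sum_{\om}\log\frac{|\Om|}{|\sP(\om)|},\qquad
\Ent(\sP\,|\,\sQ):=\frac1{|\Om|}\sum_{\om}\log\frac{|\sQ(\om)|}{|\sP(\om)\cap\sQ(\om)|}.$$
These are the Shannon entropies for a uniform point of $\Om$. A list of partitions stands for their common refinement, and $g\sP$ is the translate of $\sP$ by $g\in G$. We use freely the chain rule, subadditivity, and the fact that $\Ent(\sP\,|\,\sQ)$ does not increase when $\sQ$ is refined. The entropy of a random partition is computed separately for each outcome, and is thus a random number.

\section{The case of the alternating and symmetric groups}

The {\em product replacement graph} $\Gamma_k(G)$ has the generating $k$-tuples of $G$ as vertices, and its edges are given by the transvections. Our main result is:

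\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $n\geq5$, let $G$ be $A_n$ or $S_n$, and let
$$k\geq C(\log n)^{1/4}\log\log n.$$
Then $\Gamma_k(G)$ is connected. In particular $\Aut(F_k)$ acts transitively on the set of epimorphisms $F_k\to G$.
\end{thm}

\begin{notation}\normalfont
From now on $m$ is an integer larger than a suitable absolute constant, and
$$\la:=2^{-m/3},\qquad c:=\lceil 50\log m\rceil,\qquad L:=10^{-12}\,m^4/c^4 .$$
We let $\Om$ be a transitive $G$-set with $\log|\Om|\leq L$. We put $V:=\ell^2(\Om)$, and denote by $V_0$ the orthogonal complement of the constants. Finally $D\geq1$ is a number such that every nonzero $G$-invariant subspace of $V_0$ has dimension at least $D$.
\end{notation}

Theorem \ref{main} will be deduced from a statement valid for any finite group.

\begin{thm}\label{transitive}
Assume that $H\leq G$ has at most $D+1$ orbits on $\Om$. Then every generating $H$-class of length at least $8m$ contains a tuple for which $H_{6m}$ is transitive on $\Om$.
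\end{thm}

\subsection{Auxiliary results}

For a function on a class $X$ with values in a Hilbert space, the norm is the $L^2$-norm with respect to the uniform probability.

\begin{lemma}[Poincar\'e inequality]\label{poincare}
There is an absolute constant $C_1$ such that, for every $H$-class $X$ of length $\nu\geq m$ and every function $f$ from $X$ to a Hilbert space,
$$\|f-\E f\|^2\leq C_1\nu\,\max_s\|f\circ s-f\|^2,$$
where $s$ runs over the $H$-moves.
\end{lemma}

\proof
Let $A$ be the orthogonal projection onto the functions invariant under Nielsen moves, and let $\delta(f)$ be the maximum of $\|f\circ s-f\|$ over these moves. We have $A=A_0(1+\iota)/2$, where $A_0$ is the projection onto the $\SAut(F_\nu)$-invariants and $\iota$ is an inversion. So Theorem \ref{T} gives
\begin{equation}\label{kazhdan}
\|f-Af\|^2\leq C_2\,\nu\,\delta(f)^2,\qquad C_2:=(C_0+1)^2 .
\end{equation}
Let $R_a$ be the average over the moves $y_a\mapsto hy_a$, $h\in H$. The $R_a$ are commuting orthogonal projections; let $R$ be their product.

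We claim that $\|ARA\|\leq1/4$ on the functions of mean zero. Let $v$ be a unit eigenvector of mean zero, with eigenvalue $1-\epsilon>0$. Then $Av=v$ and $\|v-Rv\|^2=\epsilon$. Moreover $\epsilon>0$, since a function invariant under all the $H$-moves is constant. For $S\subset\{1,\dots,\nu\}$ put
$$v_S:=\prod_{a\in S}(1-R_a)\prod_{a\notin S}R_a\ v .$$
These vectors are orthogonal and their sum is $v$. Since $v$ is invariant under permutations of the entries, $\|v_S\|^2=\alpha_{|S|}$ depends only on $|S|$. In particular $\alpha_2\leq\epsilon/\binom\nu2$.

The function $u:=R_3\cdots R_\nu v=\sum_{S\subset\{1,2\}}v_S$ is invariant under the Nielsen moves involving only $y_1,y_2$. Let $\Delta$ be the average over the maps $(y_1,y_2)\mapsto(hy_1,hy_2)$. The move $(y_1,y_2)\mapsto(y_1,y_1y_2)$ conjugates $R_1$ to $\Delta$, whence
$$\|\Delta u\|^2=\|R_1u\|^2=\alpha_0+\alpha_1 .$$
On the other hand $\Delta$ commutes with all the $R_a$, and $\Delta R_1=\Delta R_2=R_1R_2$. Thus $\Delta$ kills $v_{\{1\}}$ and $v_{\{2\}}$, and $\|\Delta u\|^2\leq\alpha_0+\alpha_2$. It follows that $\alpha_1\leq\alpha_2$ and $\|u-Rv\|^2\leq3\alpha_2$.

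The same applies to any pair of indices, so $\delta(Rv)^2\leq12\alpha_2$. By \eqref{kazhdan},
$$\epsilon(1-\epsilon)=\|Rv-ARv\|^2\leq\frac{24\,C_2\,\epsilon}{\nu-1},$$
which proves the claim since $\nu$ is large.

For $f$ of mean zero we have therefore $\|ARf\|\leq\|f\|/2$, and
$$\|f\|\leq\|f-Af\|+\|f-Rf\|+\tfrac12\|f\| .$$
We conclude by \eqref{kazhdan} and by the inequality $\|f-Rf\|^2\leq\sum_a\|f-R_af\|^2$.
\qed

\begin{lemma}[Averages over subproducts]\label{subproducts}
Let $X$ be an $H$-class of length $\nu\geq m$. Let $I\subset\{1,\dots,\nu\}$ have at least $\nu-1$ elements, and let $u$ be a word in the letters with index outside $I$. Let $\sS$ be the family of the subsets of $I$ with at least three elements, and for $S\in\sS$ put $w_S:=(\prod_{a\in S}y_a)\,u$, the product being in increasing order. Then, for every function $f$ from $G$ to a Hilbert space, the average $F:=|\sS|^{-1}\sum_S f(w_S)$ satisfies
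$$\E\,\|F-\E f(y_1)\|^2\leq\frac\la2\ \E\,\|f(y_1)\|^2 .$$
\end{lemma}

\proof
By Remark \ref{words}, $\E F=\E f(y_1)$. Let $s$ be an $H$-move, involving only the indices $a,b$, and put $d_S:=f(w_S\circ s)-f(w_S)$. Since $S\not\subset\{a,b\}$, both words have the law of $y_1$, and $\|d_S\|^2\leq4\,\E\|f(y_1)\|^2$.

Assume that neither $S\setminus S'$ nor $S'\setminus S$ is contained in $\{a,b\}$. Then the four pairs of words which occur in $\langle d_S,d_{S'}\rangle$ have the law of $(y_1,y_2)$, so this inner product is zero. There are at most $4\cdot3^{|I|}$ other pairs $(S,S')$, while $|\sS|\geq2^{|I|-1}$. Hence
$$\|F\circ s-F\|^2\leq64\,(3/4)^{\nu-1}\,\E\|f(y_1)\|^2 .$$
As $3/4<2^{-1/3}$, the result follows from Lemma \ref{poincare}.
\qed

\begin{lemma}[Spectral gap]\label{gap}
Let $X$ be a generating $H$-class of length at least $m$, and write $y:=y_1$.
\begin{description}
\item[i)] If $\xi$ is a vector in a unitary representation of $G$, with invariant component $\xi^G$, then $\E\langle y\xi,\xi\rangle\leq\|\xi^G\|^2+\la\|\xi\|^2$.
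\item[ii)] If $Q$ is an orthogonal projection of rank $q$ in $V$, then
$$\E\tr(Qy^{-1}Qy)\leq1+q^2/D+\la q .$$
The term $1$ can be omitted if the image of $Q$ lies in $V_0$.
\item[iii)] If $B\subset G$ and $\rho:=\Prob(y\in B)$, then $\Prob(y_1\in B,\ y_2\in B)\leq2\rho(\rho+\la)$.
\end{description}
\end{lemma}

\proof
We use Lemma \ref{subproducts} with all the indices in $I$ and with $u=1$.

i) We may assume that there are no nonzero invariant vectors. The operator $\E\,y$ is self-adjoint, because $y^{-1}$ has the law of $y$. Let $t$ be its largest eigenvalue and $\xi$ a unit eigenvector. If $t=1$, then $\xi$ is fixed by the first entry of every tuple of $X$, hence by all the entries and by $H$, hence by $G$. So $t<1$.

Take $f(g):=g\xi-\xi$, so that $\E\|f(y)\|^2=2(1-t)$. For $S\neq S'$ some letter occurs exactly once in $w_{S'}^{-1}w_S$, thus $\E\langle w_S\xi,w_{S'}\xi\rangle=t$. The variance of $F$ is therefore at least $t-t^2$. We get $t(1-t)\leq\la(1-t)$, that is, $t\leq\la$.

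ii) Apply i) to the action by conjugation on the operators, with the Hilbert--Schmidt norm. The operator $Q^G$ lies between $0$ and $1$, has trace $q$, and commutes with $G$. Its eigenvalues on $V_0$ have multiplicity at least $D$, so they are at most $q/D$. Hence $\tr((Q^G)^2)\leq1+q^2/D$, where the term $1$ comes from the constants.

iii) Take for $f$ the characteristic function of $B$; then $\E F^2\leq\rho^2+\la\rho$. For at least half of the pairs $(S,S')$ neither set contains the other, and then $(w_S,w_{S'})$ has the law of $(y_1,y_2)$.
\qed

The next lemma applies the gap $m$ times to one pair of subspaces.

\begin{lemma}[Expansion of subspaces]\label{subspaces}
Let $X$ be a generating $H$-class of length at least $3m$. Let $\Pi_0,\Pi_1$ be orthogonal projections in $V$, of ranks $r_0,r_1$, such that
$$r_0\leq2^{-m}D,\qquad \E\tr(\Pi_1y_1^{-1}\Pi_0y_1)\geq\tfrac34\,r_1 .$$
Then $r_1\leq32+16\cdot2^{-m^2/4}\,r_0$.
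\end{lemma}

\proof
For $m\leq i\leq2m$, let $T_i$ be the average of $z_1^{-1}\Pi_0z_1$ over the tuples $(z_1,\dots,z_i)$ which are Nielsen equivalent to $(y_1,\dots,y_i)$. Then $0\leq T_i\leq1$ and $\tr T_i=r_0$. Let $Q_i$ be the spectral projection of $T_i$ for the eigenvalues $\geq i/(4m)$. It depends only on $y_1,\dots,y_i$ and has rank at most $4r_0$. Set $q_i:=\E\tr Q_i$. From $\E\tr(\Pi_1T_{2m})\geq\frac34r_1$ and $T_{2m}\leq\frac12+Q_{2m}$ we get
\begin{equation}\label{lower}
r_1\leq4q_{2m}.
\end{equation}

Let now $m\leq i<2m$ and $y:=y_{i+1}$. Condition on the Nielsen class $Y$ of $(y_1,\dots,y_{i+1})$. This tuple is then uniform in $Y$, and $T_{i+1}$ is constant. For a unit vector $v$ put $f(g):=g^{-1}\Pi_0g\,v$, so that the mean of $f(y_1)$ over $Y$ is $T_{i+1}v$.

We apply Lemma \ref{subproducts} to $Y$, which is a class for the trivial subgroup, with $I=\{1,\dots,i\}$ and with $u=1$ or $u=y$. Averaging over the Nielsen class of the first $i$ entries is an orthogonal projection which fixes the constant functions. It sends each $f(w_S)$ to $u^{-1}T_iu\,v$. Hence, for both choices of $u$,
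$$\E_Y\|u^{-1}T_iu\,v-T_{i+1}v\|^2\leq\la .$$
If $v$ is an eigenvector of $T_{i+1}$ with eigenvalue at least $(i+1)/(4m)$, then
$$\|(1-u^{-1}Q_iu)v\|\leq4m\,\|u^{-1}T_iu\,v-T_{i+1}v\| .$$
Summing over an orthonormal basis of such vectors and averaging over $Y$, we obtain
$$\E\,\|(1-u^{-1}Q_iu)\,Q_{i+1}\|_{HS}^2\leq16m^2\la\,q_{i+1}\leq q_{i+1}/16 .$$
Put $Q_i':=y^{-1}Q_iy$. By the triangle inequality $\E\|Q_{i+1}-Q_iQ_i'Q_{i+1}\|_{HS}^2\leq q_{i+1}/4$, and therefore
$$\E\tr(Q_iQ_i')=\E\|Q_iQ_i'\|_{HS}^2\geq\E\|Q_iQ_i'Q_{i+1}\|_{HS}^2\geq q_{i+1}/4 .$$
Lemma \ref{gap} ii), applied conditionally on the stage $i$, now gives
$$q_{i+1}\leq4+4\,(4\cdot2^{-m}+\la)\,q_i\leq4+2^{-m/4}q_i .$$
Thus $q_{2m}\leq8+4\cdot2^{-m^2/4}r_0$, and we conclude by \eqref{lower}.
\qed

\begin{lemma}[Existence of a large block]\label{block}
Let $X$ be a generating $H$-class of length at least $i+3m$, and let $(\sP,\sQ)$ be a pair of partitions of $\Om$ chosen at stage $i$. For an independent uniform point $\om$, let $P$ and $Q$ be the blocks of $y_{i+1}\sP$ and of $\sQ$ which contain $\om$. Assume that with probability at least $39/40$ all of the following hold:
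\begin{description}
\item[(a)] $|P\cap Q|\geq\frac9{10}|Q|$;
\item[(b)] $|Q|\geq2^{-m^2/16}|P|$;
\item[(c)] $|P|\geq2^{m^2/10}\,|\Om|/D$.
\end{description}
Then, for some outcome, $\sP$ has a block with at least $|\Om|/m^5$ points.
\end{lemma}

\proof
By conditioning we may assume that $i=0$ and that $\sP,\sQ$ are fixed. Call a block $O$ of $\sP$ good if the three conditions hold with probability at least $19/20$ when $\om$ is uniform in $y_1O$. By Markov's inequality the good blocks cover at least half of $\Om$. Sorting them by size, we find a number $s$ and $r_1\geq1$ good blocks, with sizes in $[s,2s)$, which cover at least $|\Om|/(2L+2)$ points. Together with (c), this gives
\begin{equation}\label{sizes}
|\Om|/s\leq4(L+1)\,r_1,\qquad|\Om|/s\leq2^{1-m^2/10}D .
\end{equation}

Let $\Pi_1$ be the projection onto the span of the characteristic functions of these blocks. Define $\Pi_0$ in the same way from the blocks of $\sQ$ of size at least $2^{-m^2/16}s$. Its rank satisfies $r_0\leq2^{m^2/16}|\Om|/s\leq2^{-m}D$. For each of our good blocks $O$, conditions (a) and (b) give
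$$\E\,\frac{\|\Pi_0\mathbf 1_{y_1O}\|^2}{|O|}=\E\sum_Q\frac{|y_1O\cap Q|^2}{|O|\,|Q|}\geq\frac9{10}\cdot\frac{19}{20}\geq\frac34,$$
the sum being over the blocks which define $\Pi_0$. By Lemma \ref{subspaces} and \eqref{sizes} we get $r_1\leq32+r_1/2$. Hence $r_1\leq64$ and $s\geq|\Om|/(256(L+1))\geq|\Om|/m^5$.
\qed

To obtain condition (a) we use the following principle: the information shared by many members of a symmetric family is almost contained in the other members.

\begin{lemma}[Common information]\label{common}
Let $\sU,\sZ_1,\dots,\sZ_{2c}$ be random partitions of $\Om$. Assume that the law of $(\sZ_1,\dots,\sZ_{2c})$ is invariant under permutations, and that $\E\Ent(\sU\,|\,\sZ_a)\leq\eta$ for $a\leq c$. Then
$$\E\Ent(\sU\,|\,\sZ_{c+1},\dots,\sZ_{2c})\leq2^{-c}L+4^c\eta .$$
\end{lemma}

\proof
Order the $N=\binom{2c}c$ subsets $S\subset\{1,\dots,2c\}$ of cardinality $c$. For each of them choose a permutation $\sigma$ sending $\{1,\dots,c\}$ to $S$. After enlarging the probability space, we can choose $\sU_S$ so that $(\sU_S,\sZ_{\sigma(1)},\dots,\sZ_{\sigma(2c)})$ has the law of $(\sU,\sZ_1,\dots,\sZ_{2c})$. Let $\sZ^S$ be the common refinement of the $\sZ_a$ with $a\notin S$. We have
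$$\Ent(\sU_S\,|\,\sZ^S)\leq\Ent\big(\sU_S\,|\,(\sU_{S'})_{S'<S}\big)+\sum_{S'<S}\Ent(\sU_{S'}\,|\,\sZ^S).$$
The mean of the left hand side is the quantity to be estimated. Every $S'\neq S$ contains an index outside $S$, so each term of the last sum has mean at most $\eta$. By the chain rule, the first terms on the right add up, over all $S$, to at most $L$. Averaging over $S$ gives the bound $L/N+N\eta$, and $2^c\leq N\leq4^c$.
\qed

\begin{lemma}[Comparison of partitions]\label{compare}
Let $X$ be an $H$-class of length greater than $i+2c$. Let $\sM,\sM'$ be random partitions of $\Om$, with $\sM$ chosen at stage $i$, such that
\begin{equation}\label{nested}
\E\Ent(\sM'\,|\,x\sM)\leq2^{-10c}L\qquad\text{for }x=1,\,y_{i+1},\dots,y_{i+c}.
\end{equation}
Let $\sQ$ be the common refinement of $y_{i+c+1}\sM,\dots,y_{i+2c}\sM$, and put $g:=y_{i+2c+1}$. Then
\begin{align}
\E\Ent(g\sM'\,|\,\sQ)&\leq m^{-40},\label{first}\\
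\E\Ent(\sQ)-\E\Ent(\sM')&\leq(c+1)\big(\E\Ent(\sM)-\E\Ent(\sM')\big)+1.\label{second}
\end{align}
In particular, condition (a) of Lemma \ref{block} for the blocks of $g\sM'$ and $\sQ$ fails with probability at most $7m^{-40}$.
\end{lemma}

\proof
Put $\eta:=2^{-10c}L$. Set $\sZ_a:=gy_{i+a}\sM$ for $a\leq c$, and $\sZ_a:=y_{i+a}\sM$ for $c<a\leq2c$. Nielsen moves on the tail preserve the joint law of $\sM$ and of the tuple. So this family has the law of $(y_{i+a}\sM)_{a\leq2c}$, which is invariant under permutations. Lemma \ref{common} with $\sU=g\sM'$ gives \eqref{first}, because $2^{-c}\leq m^{-50}$ and $L\leq m^4$.

Next, $\E\Ent(\sQ)\leq\E\Ent(\sM)+c\,\E\Ent(y_{i+1}\sM\,|\,\sM)$, and
\begin{align*}
\Ent(y_{i+1}\sM\,|\,\sM)&\leq\Ent(\sM'\,|\,\sM)+\Ent(y_{i+1}\sM\,|\,\sM')\\
&=\Ent(\sM'\,|\,\sM)+\Ent(\sM'\,|\,y_{i+1}\sM)+\Ent(\sM)-\Ent(\sM').
\end{align*}
Since $2c\eta\leq1$, we get \eqref{second}. The last assertion follows from \eqref{first} and Markov's inequality, as $\log(10/9)>1/7$.
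\qed

The last two lemmas lead from a large orbit to transitivity.

\begin{lemma}[Spreading]\label{spread}
Let $X$ be a generating $H$-class of length at least $2m$, and let $W\subset\Om$ have at least $|\Om|/m^5$ points. For some tuple of $X$, the $H_m$-orbits which meet $W$ cover at least $0.999\,|\Om|$ points.
\end{lemma}

\proof
If $W$ has density $\mu\leq0.999$, Lemma \ref{gap} i) gives a tuple with $|W\cap y_1W|\leq(\mu+\la)|W|$. Then $|W\cup y_1W|\geq1.0005\,|W|$. We repeat the argument with this union and with the $H_1$-class of the tail, and so on. Since $1.0005^m>m^5$, at most $m$ steps are needed.
\qed

\begin{lemma}[Absorption]\label{absorb}
Let $X$ be a generating $H$-class of length at least $2m$. If $H$ has an orbit $O$ with at least $\frac9{10}|\Om|$ points, then $H_m$ is transitive on $\Om$ for some tuple of $X$.
\end{lemma}

\proof
Let $Z:=\Om\setminus O$, of density $z\leq1/10$. Choose a tuple of $X$ for which the $H_1$-orbit $O'$ containing $O$ is as large as possible. Let $Z':=\Om\setminus O'$, of density $z'\leq z$. We claim that $z'\leq2z^2$.

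By Lemma \ref{gap} i), applied to the $H_1$-class of the tail, we may assume that $|Z'\cap y_2Z'|\leq(z'+\la)|Z'|$. For any $h,h'\in H_1$, the element $x:=hy_2h'$ is the first entry of a tuple of $X$. The complement of the $\langle H,x\rangle$-orbit containing $O$ lies in $Z\cap xZ$. By the choice of $O'$, we have thus $|Z'|\leq|Z\cap xZ|$.

We average this inequality over $h$ and $h'$. Since $H_1$ is transitive on $O'$, the $H_1$-average of $\mathbf 1_Z$ is
$$\phi=\mathbf 1_{Z'}+\frac{z-z'}{1-z'}\,\mathbf 1_{O'}\leq\mathbf 1_{Z'}+z .$$
Hence
$$z'\leq\frac{\langle y_2\phi,\phi\rangle}{|\Om|}\leq z'(z'+\la)+2zz'+z^2\leq\frac{z'}2+z^2,$$
which is the claim.

We now repeat the argument with $H_1$ in place of $H$. After $r$ steps the complement of the orbit has density at most $2^{-2^r}$. It is empty for $r=m$, since $2^m>L$.
\qed

\subsection{Proof of Theorem \ref{transitive}}

To {\em fix} $r$ entries will mean to choose a tuple in the class, to replace $H$ by $H_r$, and to replace the class by the $H_r$-class of the tail. The remaining entries are then numbered again from $1$. We must reach a transitive subgroup by fixing at most $6m$ entries. By Lemmas \ref{spread} and \ref{absorb}, it suffices to reach
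\begin{equation}\label{goal}
\text{an orbit with at least $|\Om|/m^5$ points}
\end{equation}
by fixing at most $4m$ entries.

We denote by $\sP_j$ the partition of $\Om$ into $H_j$-orbits. Observe that $\sM=\sP_j$ and $\sM'=\sP_{j+c}$ satisfy \eqref{nested} for $i=j$, the left hand side being zero.
\medskip

\noindent 1. {\em We reduce the number of orbits.}
Let $Q$ be the projection onto the $H$-fixed vectors of $V_0$, and write its rank as $pD$. The number of orbits is $pD+1$, so $p\leq1$. The space of vectors of $V_0$ fixed by $\langle H,y\rangle$ has dimension at most $\frac14\|(1+y)Q\|_{HS}^2$, and also at most $\tr(Qy^{-1}Qy)$. By Lemma \ref{gap} i) and ii), fixing one entry we can replace $p$ by a number not exceeding $\min\{\frac34p,\ p(p+\la)\}$.

After five steps $u:=2p$ is at most $1/2$. Each further step replaces $u$ by at most $u\cdot\max\{u,2\la\}$. After $\lceil\log m\rceil$ of these we have $u\leq2\la\leq2^{-m/4}$, and after $\lceil m/2\rceil$ more we have $u\leq2^{-m^2/8}$.

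So, having fixed at most $m$ entries, either $H$ is transitive and we are done, or it has at most $2pD\leq2^{-m^2/8}D$ orbits. In the second case, for a uniform point $\om$,
\begin{equation}\label{few}
\Prob\big(|H\om|<2^{m^2/10}|\Om|/D\big)\leq2^{-m^2/40}.
\end{equation}

\noindent 2. {\em We enlarge most of the orbits.}
Set
$$K:=10^{-6}m^3/c^2,\quad b:=2c+1,\quad\ell_j:=\log|H_j\om|,\quad\ell^*:=K+\log(|\Om|/D).$$
For the multiples $j$ of $b$ with $0\leq j\leq m-b$, consider
$$d_j:=\E\big[(\ell_{j+b}-\ell_j)\,\mathbf 1_{\{\ell_{j+b}<\ell^*\}}\big].$$
The quantities in brackets add up to at most $L$, and to at most $K$ if $|H\om|\geq|\Om|/D$. By \eqref{few} we have $\sum d_j\leq K+1$. We can then choose $j$ with $d_j\leq12cK/m$.

Apply Lemma \ref{compare} to $\sP_j$ and $\sP_{j+c}$, obtaining $\sQ$ and $g=y_{j+b}$. The blocks $P$ of $g\sP_{j+c}$ and $Q$ of $\sQ$ which contain $\om$ lie in the orbit $O:=H_{j+b}\,\om$. On each such orbit, $\sQ$ is the common refinement of $c$ translates of $\sP_j$ by elements preserving the orbit. Subadditivity of the entropy on each orbit gives
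$$\E\big[\log(|O|/|Q|)\,\mathbf 1_{\{\ell_{j+b}<\ell^*\}}\big]\leq c\,d_j\leq12\cdot10^{-6}m^2 .$$
Hence condition (b) of Lemma \ref{block} fails with probability at most $10^{-3}+\Prob(\ell_{j+b}\geq\ell^*)$. Conditions (a) and (c) fail with probabilities at most $7m^{-40}$ and $2^{-m^2/40}$.

If $\Prob(\ell_{j+b}\geq\ell^*)\leq1/100$, then Lemma \ref{block} applies to $(\sP_{j+c},\sQ)$ at stage $j+2c$, and gives \eqref{goal}.

Otherwise, for some tuple, at least $|\Om|/100$ points lie in $H_m$-orbits of size at least $2^{\ell^*}$. We fix these $m$ entries, and $m$ more by Lemma \ref{spread}. From now on we may thus assume that
\begin{equation}\label{margin}
\Prob\big(|H\om|<2^K|\Om|/D\big)\leq10^{-3}.
\end{equation}
At most $3m$ entries have been fixed, and at least $5m$ remain.
\medskip

\noindent 3. {\em We find pairs of points which are very rarely separated.}
The numbers $e_j:=\E\Ent(\sP_j)$ are non-increasing and lie in $[0,L]$. Choose $j$ such that $t:=j+3c\leq m$ and $e_j-e_t\leq6cL/m$. Lemma \ref{compare}, applied to $\sP_j$ and $\sP_{j+c}$, gives a partition $\sQ$, determined by the stage $j+2c$, with
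\begin{equation}\label{Q}
\E\Ent(y_{j+2c+1}\sP_{j+c}\,|\,\sQ)\leq m^{-40},\qquad\E\Ent(\sQ)\leq e_t+12c^2L/m+1 .
\end{equation}

Let $\om$ be uniform in $\Om$, and let $\om'$ be uniform in $\sQ(\om)$. This pair is chosen at stage $j+2c$. For $j+2c\leq i\leq t$, let $B_i$ be the set of those $g\in G$ for which $g\sP_i$ separates $\om$ from $\om'$. Let $\rho_i$ be the probability that $y_{i+1}\in B_i$, conditionally on the stage $i$ and on $(\om,\om')$. Since $\sP_{j+2c}$ is coarser than $\sP_{j+c}$, and $1-x\leq\log(1/x)$ on $(0,1]$, the first part of \eqref{Q} gives $\E\rho_{j+2c}\leq m^{-40}$.

The partition $\sP_{i+1}$ is coarser than both $\sP_i$ and $y_{i+1}\sP_i$. So, if $y_{i+2}\in B_{i+1}$, then both $y_{i+2}$ and $y_{i+2}y_{i+1}$ belong to $B_i$. Given the stage $i$, these two elements have the joint law of $(y_{i+1},y_{i+2})$. By Lemma \ref{gap} iii),
$$\E\,[\,\rho_{i+1}\mid\text{stage }i,\ \om,\om'\,]\leq2\rho_i(\rho_i+\la).$$

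Define $\tau_{j+2c}:=m^{-20}$ and $\tau_{i+1}:=\max\{\tau_i^{3/2},\la\}$. Then $\la\leq\tau_i\leq m^{-20}$, and $\tau_t=\la$ because $(3/2)^c\geq m$. By Markov's inequality,
$$\Prob(\rho_{j+2c}>\tau_{j+2c})\leq m^{-20},\qquad
\Prob(\rho_i\leq\tau_i,\ \rho_{i+1}>\tau_{i+1})\leq4\tau_i^{1/2}\leq4m^{-10}.$$
Adding up, we find
\begin{equation}\label{rare}
\Prob(\rho_t>\la)\leq m^{-9}.
\end{equation}

\noindent 4. {\em We construct a sequence of partitions whose entropy varies more slowly.}
Let $N:=\lfloor m/(100c)\rfloor$. For $0\leq l\leq N$ set
$$i_l:=t+lc,\qquad R_l:=2^{10c(N-l)}\leq2^{m/10}.$$
Given the tuple, draw $R_l$ elements $g_{l,1},\dots,g_{l,R_l}$ from the conditional law of $y_{i_l+1}$ given the stage $i_l$. All these choices are made independently of each other and of $(\om,\om')$. Let $\sM_l$ be the common refinement of the partitions $g_{l,r}\sP_t$, for $1\leq r\leq R_l$. It is chosen at stage $i_l$. Put $f_l:=\E\Ent(\sM_l)$, so that $f_N=e_t$.

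By \eqref{rare}, $\sM_0$ separates $\om$ from $\om'$ with probability at most $m^{-9}+R_0\la\leq1/L$. The two points are independent once their common block of $\sQ$ is given. Fano's inequality, applied to $\sM_0(\om')$ as a guess for $\sM_0(\om)$, gives then $\E\Ent(\sM_0\,|\,\sQ)\leq2$. By \eqref{Q},
\begin{equation}\label{budget}
f_0-e_t\leq\Lambda:=13c^2L/m=13\cdot10^{-12}\,m^3/c^2 .
\end{equation}

We check now that, for $l<N$, the partitions $\sM=\sM_l$ and $\sM'=\sM_{l+1}$ satisfy \eqref{nested} with $i=i_l$. Let $x$ be one of $1,y_{i+1},\dots,y_{i+c}$. Then
$$\Ent(\sM_{l+1}\,|\,x\sM_l)\leq\sum_{r=1}^{R_{l+1}}\Ent(x^{-1}g_{l+1,r}\sP_t\,|\,\sM_l).$$
Condition on the stage $i$ and on the elements defining $\sM_l$. The pair $(x,g_{l+1,r})$ has then the law of $(x,y_{i+c+1})$. By Remark \ref{words}, $x^{-1}g_{l+1,r}$ has the law of $y_{i+1}$. It is therefore one more independent sample of the kind used to define $\sM_l$.

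For such samples $g_1,g_2,\dots$, the numbers $\E\Ent(g_{r+1}\sP_t\,|\,g_1\sP_t,\dots,g_r\sP_t)$ are non-increasing in $r$ by symmetry, and their sum is at most $L$. Hence each term of the sum above has mean at most $L/R_l$. Since $R_{l+1}/R_l=2^{-10c}$, we get \eqref{nested}.

In particular $f_{l+1}\leq f_l+2^{-10c}L$, and so
\begin{equation}\label{all}
f_l-e_t\leq\Lambda+1\qquad\text{for all }l .
\end{equation}

\noindent 5. {\em We obtain a large orbit.}
By \eqref{budget} there is an $l<N$ with $f_l-f_{l+1}\leq\Lambda/N\leq200c\Lambda/m$. Apply Lemma \ref{compare} to $\sM_l$ and $\sM_{l+1}$, and call $\sQ'$ and $g$ the resulting partition and element. The pair $(\sM_{l+1},\sQ')$ is chosen at stage $i_l+2c\leq2m$. Let us verify for it the hypotheses of Lemma \ref{block}.

Condition (a) fails with probability at most $7m^{-40}$.

For (b), the inequalities \eqref{first} and \eqref{second} give
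$$\E\Ent(\sQ'\,|\,g\sM_{l+1})\leq(c+1)(f_l-f_{l+1})+2\leq10^{-8}m^2 .$$
By Markov's inequality, $|P\cap Q|<2^{-m^2/16}|P|$ has probability at most $10^{-3}$, and the same holds for the failure of (b).

For (c), observe that $|P|$ has the law of $|\sM_{l+1}(\om)|$. The partition $\sM_{l+1}$ refines $g_{l+1,1}\sP_t$, and by \eqref{all}
$$\E\Ent(\sM_{l+1}\,|\,g_{l+1,1}\sP_t)=f_{l+1}-e_t\leq\Lambda+1 .$$
Markov's inequality and \eqref{margin} show that, with probability at least $1-2\cdot10^{-3}$,
$$|P|\geq2^{K-1000(\Lambda+1)}\,|\Om|/D\geq2^{m^2/10}\,|\Om|/D .$$

The total probability of failure is less than $1/40$. By Lemma \ref{block}, for some outcome $\sM_{l+1}$ has a block with at least $|\Om|/m^5$ points. This block is contained in a translate of an $H_t$-orbit. Fixing $t\leq m$ entries we reach \eqref{goal}, and Theorem \ref{transitive} is proved.
\qed

\subsection{Proof of Theorem \ref{main}}

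It is enough to show that every generating $k$-tuple is Nielsen equivalent to one whose first $k-2$ entries generate $G$. Indeed, fix a generating pair $s_1,s_2$ of $G$. By transvections we can then change the last two entries into $s_1,s_2$, and afterwards all the others into $1$. So there is only one Nielsen class. Since $(1,\dots,1,s_1,s_2)$ is fixed by an inversion, its orbits under $\Aut(F_k)$ and under $\SAut(F_k)$ coincide, and $\Gamma_k(G)$ is connected.

Every generating tuple contains a generating subtuple with at most $\log|G|$ entries. This settles the case $n\leq7$, if $C$ is large.

Let $n\geq8$. We can choose $m$, at most an absolute constant times $(\log n)^{1/4}\log\log n$, so that $L\geq6\log n$. We take $C$ so large that $k\geq38m$.

For $1\leq r\leq6$, let $\Om_r$ be the set of ordered $r$-tuples of distinct elements of $\{1,\dots,n\}$. Then $\log|\Om_r|\leq L$, and $A_n$ is transitive on $\Om_r$. Every nontrivial irreducible complex representation of $A_n$ has dimension at least $n-1$, so we may take $D=n-1$. An $(r-1)$-transitive subgroup has at most $n=D+1$ orbits on $\Om_r$, and so does the trivial subgroup on $\Om_1$.

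Starting from $H=1$, we apply Theorem \ref{transitive} to $\Om_1,\dots,\Om_6$ in turn. Each application fixes $6m$ entries, and at least $8m$ are available each time. We obtain a Nielsen equivalent tuple whose first $36m$ entries generate a $6$-transitive group. By the classification of the finite simple groups, such a group contains $A_n$ (see \cite{Ca}, Chapter 4).

If this group is not $G$, then $G=S_n$ and one of the other entries is odd; we move it to the position $36m+1$. In either case $G$ is generated by the first $36m+1\leq k-2$ entries.
\qed

\begin{remark}\normalfont
By the correspondence of \cite{MW}, for $G$ and $k$ as in Theorem \ref{main} any two orientation preserving free actions of $G$ on the handlebody of genus $1+|G|(k-1)$ are conjugate by a homeomorphism.
\end{remark}

\begin{thebibliography}{KKN}

\bibitem[AG]{AG} N. Avni, S. Garion, {\em Connectivity of the product replacement graph of simple groups of bounded Lie rank}, J. Algebra 320 (2008), 945--960.

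\bibitem[BLS]{BLS} L. Babai, E. M. Luks, \'A. Seress, {\em Fast management of permutation groups I}, SIAM J. Comput. 26 (1997), 1310--1342.

\bibitem[Ca]{Ca} P. J. Cameron, {\em Permutation groups}, London Math. Soc. Student Texts 45, Cambridge University Press, 1999.

\bibitem[CP]{CP} G. Cooperman, I. Pak, {\em The product replacement graph on generating triples of permutations}, preprint, 2000.

\bibitem[DG]{DG} P. Diaconis, R. Graham, {\em The graph of generating sets of an abelian group}, Colloq. Math. 80 (1999), 31--38.

\bibitem[Du]{Du} M. J. Dunwoody, {\em Nielsen transformations}, in: Computational problems in abstract algebra, Pergamon, 1970, 45--46.

\bibitem[EJ]{EJ} M. Ershov, A. Jaikin-Zapirain, {\em Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010), 303--347.

\bibitem[Ev]{Ev} M. J. Evans, {\em $T$-systems of certain finite simple groups}, Math. Proc. Cambridge Philos. Soc. 113 (1993), 9--22.

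\bibitem[GK]{GK} P. G\'acs, J. K\"orner, {\em Common information is far less than mutual information}, Problems of Control and Information Theory 2 (1973), 149--162.

\bibitem[Gi]{Gi} R. Gilman, {\em Finite quotients of the automorphism group of a free group}, Canad. J. Math. 29 (1977), 541--551.

\bibitem[KKN]{KKN} M. Kaluba, D. Kielak, P. W. Nowak, {\em On property (T) for $\Aut(F_n)$ and ${\rm SL}_n(\mathbb Z)$}, Ann. of Math. 193 (2021), 539--562; arXiv:1812.03456.

\bibitem[Lu]{Lu} A. Lubotzky, {\em Dynamics of $\Aut(F_n)$ actions on group presentations and representations}, arXiv:1109.0155.

\bibitem[LP]{LP} A. Lubotzky, I. Pak, {\em The product replacement algorithm and Kazhdan's property (T)}, J. Amer. Math. Soc. 14 (2001), 347--363.

\bibitem[LZ]{LZ} A. Lubotzky, E. Zelmanov, {\em Dimension expanders}, J. Algebra 319 (2008), 730--738.

\bibitem[MW]{MW} D. McCullough, M. Wanderley, {\em Free actions on handlebodies}, J. Pure Appl. Algebra 181 (2003), 85--104.

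\bibitem[Pak]{Pak} I. Pak, {\em What do we know about the product replacement algorithm?}, in: Groups and computation III, de Gruyter, 2001, 301--347.

\bibitem[Rep]{Rep} {\em Representations of $\Aut(F_n)$ and the baby Wiegold conjecture}, preprint, arXiv:2612.18979.

\bibitem[Wh]{Wh} J. Whiston, {\em Maximal independent generating sets of the symmetric group}, J. Algebra 232 (2000), 255--268.

\end{thebibliography}

\end{document}
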